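\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\e}{\epsilon}
\title{Global Solutions to the Energy Critical Yang-Mills Problem with Arbitrary Radiation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the equivariant $SO(4)$ Yang-Mills equation on $\mathbb R^{1+4}$, and show that every finite energy free wave is the radiation of a one-parameter family of global solutions containing one soliton. The length scale of any solution of this type lies between $\exp(-o(\sqrt{\log t}))$ and $o(t)$, and neither bound can be improved. For radiation with symbol-type bounds, we construct solutions with an explicit length scale. This extends a theorem of Pillai to the optimal range of its parameter, produces infinite time blow-up, relaxation and oscillation, and leads to a characterization of all monotone infinite time blow-up rates for a single soliton.
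\end{abstract}
\maketitle

\section{Introduction}
For connections of the form $A_\mu^{ij}=(\delta^i_\mu x^j-\delta^j_\mu x^i)(u(t,|x|)-1)/|x|^2$, the $SO(4)$ Yang-Mills system on $\mathbb R^{1+4}$ becomes
\begin{equation}\label{ym}
u_{tt}=u_{rr}+\frac1ru_r+\frac{2u(1-u^2)}{r^2}.
\end{equation}
Its conserved energy $\frac12\int(u_t^2+u_r^2+r^{-2}(1-u^2)^2)\,rdr$ is scale invariant, and its solitons are
\[
Q_\lambda(r)=\frac{\lambda^2-r^2}{\lambda^2+r^2},\qquad\lambda>0.
\]
(This function is called $Q_{1/\lambda}$ in \cite{P}.) Let $\Box=\partial_t^2-\partial_r^2-r^{-1}\partial_r+4r^{-2}$, write $\vec u=(u,u_t)$ and $\vec Q_\lambda=(Q_\lambda,0)$, and let
\[
\|(f,g)\|_\E^2=\int_0^\infty\Big(f_r^2+\frac{4f^2}{r^2}+g^2\Big)rdr.
\]
A \emph{free wave} is a solution of $\Box v=0$ with $\vec v\in C(\mathbb R;\E)$.

\begin{definition}
A solution of \eqref{ym} on $[T_0,\infty)$ is a one-soliton solution, with radiation $v$ and length scale $\lambda(t)>0$, if $v$ is a free wave and
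\[
\|\vec u(t)-\vec Q_{\lambda(t)}-\vec v(t)\|_\E\to0,\qquad t\to\infty.
\]
\end{definition}
This determines $\lambda(t)$ up to a factor $1+o(1)$. When an exact value is needed, we fix it by the orthogonality condition \eqref{orth}.

Pillai \cite{P} constructed such solutions for a special class of radiation. Let $b>\frac23$, let $|f^{(k)}(t)|\le C_kt^{-k}\log^{-b}t$ for all $k\ge0$ and large $t$, and let $\lambda_0>0$ satisfy
\begin{equation}\label{pil}
\frac{\lambda_0''}{\lambda_0}=\frac{f'}t,\qquad\frac{|\lambda_0'|}{\lambda_0}\le\frac C{t\log^bt}.
\end{equation}
With $\psi$ a smooth cutoff to large times, put
\begin{equation}\label{v1}
v_1(t,r)=\int_0^\infty\sin(t\xi)J_2(r\xi)\,\frac8{3\pi\xi^2}\int_0^\infty\frac{(\psi f)'(s)}s\sin(s\xi)\,ds\,d\xi .
\end{equation}
Theorem 1.1 of \cite{P} provides a one-soliton solution with radiation $v_1$ and length scale $(1+o(1))\lambda_0(t)$, with a remainder of energy $O(\log^{2-4b}t)$. All of these length scales have a finite positive limit. Our main theorem removes every hypothesis on the radiation.

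\begin{theorem}\label{thmA}
Let $v$ be any free wave. There exists $T_0$ such that, for every $\lambda_*>0$, there is a one-soliton solution on $[T_0,\infty)$ with radiation $v$ and with $\lambda(T_0)=\lambda_*$.
\end{theorem}

For the following class of radiation we can also prescribe the length scale.

\begin{definition}\label{adm}
Let $h>0$ be locally Lipschitz on $[0,\infty)$, with $(1+t)|h'|\le h/10$ and $\Theta(t):=\int_t^\infty h(s)^2\frac{ds}s<\infty$ for $t\geq1$. A function $a\in C^\infty(\mathbb R)$ is $h$-admissible if
\[
|a(t)-a(-t)|+\sum_{j=1}^4(1+|t|)^j|a^{(j)}(t)|\le h(|t|),\qquad t\in\mathbb R.
\]
\end{definition}

\begin{theorem}\label{thmB}
Let $a$ be $h$-admissible, $c_0>0$, and $\mu(t)=c_0e^{a(t)}$. Then
\begin{equation}\label{va}
v(t,r)=\frac{4r^2}{9\pi}\int_{-1}^1a''(t+rs)(1-s^2)^{3/2}ds
\end{equation}
is a free wave, and \eqref{ym} has a solution, defined for all large $t$, such that
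\[
\|\vec u(t)-\vec Q_{\mu(t)}-\vec v(t)\|_\E\le C\,\Theta(t).
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $b>\frac12$, and let $f,\lambda_0,v_1$ be as above. Then \eqref{ym} has a solution $u=Q_{\lambda_0(t)}+v_1+v_e$, defined for all large $t$, with $\|\vec v_e(t)\|_\E^2\le C\log^{2-4b}t$.
\end{corollary}

Our last theorem describes which length scales can occur.

\begin{theorem}\label{thmC}
\textup{(a)} Every one-soliton solution satisfies
\[
\liminf_{t\to\infty}\frac{\log\lambda(t)}{\sqrt{\log t}}\ge0,\qquad\lim_{t\to\infty}\frac{\lambda(t)}t=0.
\]
\textup{(b)} Every positive, locally absolutely continuous function $\lambda_0$ with
\begin{equation}\label{rate}
\int_1^\infty t\Big(\frac{\lambda_0'(t)}{\lambda_0(t)}\Big)^2dt<\infty
\end{equation}
is the length scale of a one-soliton solution. A nonincreasing function is the length scale of a one-soliton solution if and only if it equals $(1+o(1))\lambda_0(t)$ for such a $\lambda_0$.

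\noindent\textup{(c)} Let $0<\beta(t)=o(t)$. There is a dense $G_\delta$ set of free waves $v$ such that every one-soliton solution with radiation $v$ has $\lambda(t)>\beta(t)$ for arbitrarily large $t$.
\end{theorem}

\begin{remark}
The range $b>\frac12$ is optimal. For $f=\log^{-b}t$, the Hankel transform of $\partial_tv_1(0)$ is comparable to $\xi^{-1}\log^{-b}(1/\xi)$ near $\xi=0$ (see \cite[Remark 1.5]{P}), so $v_1$ has infinite energy when $0<b\le\frac12$.
\end{remark}

\begin{remark}
Condition \eqref{rate} allows $\lambda_0=\exp(\pm\log^\alpha t)$ for $0<\alpha<\frac12$, as well as $\lambda_0=2+\sin\log\log t$, for large $t$. The convergence of the length scale in \cite{P} reflects the choice $v_1(0)=0$, which makes $a$ odd, and so forces $a(t)\to0$.

The lower bound in \textup{(a)} is sharp. Given $0<\theta(t)\to0$, choose $s_{n+1}\ge2s_n$ with $\sum\theta(e^{s_n})^2<\infty$. Let $\log\lambda_0(e^s)$ vanish at $s=0$, with slope $-2\theta(e^{s_n})s_n^{-1/2}$ on $[s_n/2,s_n]$ and slope zero elsewhere. Then \eqref{rate} holds, and $\log\lambda_0(t)\le-\theta(t)\sqrt{\log t}$ at $t=e^{s_n}$. The upper bound is sharp by \textup{(c)} and Theorem \ref{thmA}. Part \textup{(c)} also shows that finite energy of $v$ alone does not yield a solution with $\lambda=t^{o(1)}$. We do not address uniqueness.
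\end{remark}

We turn to related work. Solutions of \eqref{ym} decompose into solitons and radiation, with $\lambda(t)=o(t)$ in the global case; see \cite{CKLS}, \cite{JiK} and \cite[Remark 1.3]{JL2}. These results do not say which radiation occurs. That question is raised for wave maps in \cite{JYZ}, where smooth radiation is excluded for finite time blow-up in equivariance classes $k\ge2$. Finite time blow-up with prescribed radiation is obtained for $k=1$ in \cite{JLR}. For \eqref{ym}, finite time blow-up was constructed in \cite{KST} and \cite{RR}, and two-bubble solutions in \cite{J}. To our knowledge, \cite{P} is the only earlier construction of one-soliton solutions of \eqref{ym} with nonzero radiation. Infinite time blow-up and relaxation are known for the quintic wave equation \cite{DK} and for 1-equivariant wave maps \cite{P1}, \cite{P2}. In both cases small negative powers of $t$ occur, in contrast with Theorem \ref{thmC}(a). A length scale driven by the low frequencies of the data appears for the 2-equivariant harmonic map heat flow in \cite{GNT} and \cite{JK}; see \cite{BPT} for Schr\"odinger maps.

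We borrow several ideas. Solving backwards from large times and passing to a limit goes back to \cite{Me} and \cite{Ma}, and was used for \eqref{ym} in \cite{J}. The Bogomolny factorization, combined with Morawetz estimates and a Riccati-type equation for the scale, is central in \cite{RS} and \cite{RR}. Quadratic corrections which give a sign to a modulation equation are used in \cite{J} and \cite{JL1}. The main new tool here is Proposition \ref{key}, which holds in the energy space and in the presence of large radiation.

\section{Notation}
The norm and inner product of $L^2(rdr)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. Given $\lambda$, we put $x=\log(r/\lambda)$, so that $dx=dr/r$ and $\partial_x=r\partial_r$. The norms $\|\cdot\|_2$, $\|\cdot\|_\infty$, $\|\cdot\|_{H^1}$ refer to $x\in\mathbb R$. Time derivatives are always taken at fixed $r$. We fix $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Let
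\[
Q=Q_\lambda=-\tanh x,\qquad\phi=1-Q^2,\qquad w=\frac{(1-Q)^2}4=\frac{r^2\phi}{4\lambda^2},\qquad\A=\partial_x-2Q.
\]
Then $Q_x=-\phi$, $\A\phi=0$, $w_x=2(1+Q)w$, $w\phi\le w_x\le\phi$ and $|w_{xx}|\lesssim w_x$. The probability measure $dw=w_xdx$ satisfies
\begin{equation}\label{mom}
\int(1+Q)\,dw=\int(1+Q)^2dw=\int\phi\,dw=\int\phi w\,dx=\tfrac23 .
\end{equation}
We write $\|\cdot\|_w$ for the norm of $L^2(dw)$. Since $w_x\approx\min(e^{4x},e^{-2x})$, we have the Poincar\'e inequality $\|f-\int f\,dw\|_w\lesssim\|f_x\|_w$. Also,
\begin{equation}\label{inv}
f(x)=f(0)\phi(x)+\int_0^x\frac{\phi(x)}{\phi(x')}\A f(x')\,dx',
\end{equation}
and the kernel is at most $4e^{-2|x-x'|}$. Young's inequality therefore gives
\begin{equation}\label{coer}
\|r^{-j}f\|_{H^1}\lesssim\|r^{-j}\A f\|_2+\lambda^{-j}\Big|\int f\,dw\Big|,\qquad j=0,1.
\end{equation}

All solutions of \eqref{ym} take values in $\vec Q_1+\E$. We set
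\[
U=1+u,\qquad p=u_t,\qquad q=u_r+\frac{1-u^2}r,\qquad\Pi=\int_r^\infty p\,\frac{dr'}{r'}.
\]
The energy equals $\frac43+\frac12(\|p\|^2+\|q\|^2)$, and it controls $\|U\|_\infty$. By Hardy's inequality, $\|\Pi\|\le\|p\|$. Equation \eqref{ym} gives
\begin{equation}\label{sys}
r^2\Box U=6U^2-2U^3,\qquad rp_t=q_x-q+2Uq,\qquad rq_t=p_x+2p-2Up.
\end{equation}
For a function $f(t,r)$ we write $q_f=f_r+2f/r$ and $\Pi_f=\int_r^\infty f_t\,dr'/r'$, so that $\|\vec f\|_\E^2=\|f_t\|^2+\|q_f\|^2$. Unless they are called absolute, constants may depend on $v$ and on an upper bound for the energy.

\section{Summary of the proof}
\textbf{1. The energy norm.} We prescribe a soliton plus $v$ at a large time $T$, and solve backwards. Weak convergence and energy conservation keep the solution close to $Q_{\lambda(t)}+v$, whatever $\lambda(t)$ does (Section 4). What remains is to keep $\lambda(t)$ away from $0$ and $\infty$ as $T\to\infty$.

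\textbf{2. The length scale.} In Section 5 we write $\frac23\lambda'/\lambda=M-N-\gamma'$. The function $\gamma$ varies by roughly $\sqrt{\log t}$ at most, and $N$ is controlled by a Morawetz estimate. The functional $M$ is chosen so that $e^{-2\gamma}M$ is nonincreasing and obeys a Riccati inequality. Hence $M\ge0$ for global solutions, and also for backward solutions with $M(T)=0$. This bounds $\lambda$ from below, and a shooting argument proves Theorem \ref{thmA} (Section 6).

\textbf{3. Asymptotics.} For admissible $a$, an energy estimate with one more derivative shows that $M-N$ is integrable, and an explicit test function identifies $\gamma$ (Section 7). For generic $v$, late wave packets are incompatible with the Riccati inequality unless $\lambda$ is large (Section 8).

\section{Control of the solution in the energy norm}
\subsection{The Cauchy problem}
Away from $r=0$, \eqref{ym} is a one-dimensional semilinear wave equation for a bounded function. Near $r=0$, $(1-u)/r^2$ solves a radial wave equation on $\mathbb R^{1+6}$, to which the small energy Strichartz theory applies; see \cite{CKM}. We use the following standard consequences. The problem is locally well posed in $\vec Q_1+\E$, with conservation of energy, finite speed of propagation and persistence of regularity. If the energy of $\vec u(t_0)$ in $\{r\le2\tau\}$ is below an absolute constant, then $u$ exists for $|t-t_0|\le\tau$, with a uniform Strichartz bound in the domain of determinacy of that set.

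\begin{lemma}\label{cauchy}
Fix a free wave $v$, and consider solutions for which $\|\vec u(t)-\vec Q_{\lambda(t)}-\vec v(t)\|_\E$ stays below a small absolute constant. Such a solution cannot cease to exist at a finite time while $\lambda$ is bounded away from $0$. A sequence of such solutions on a compact interval, with $|\log\lambda|$ uniformly bounded, has a subsequence which converges weakly at every time to a solution.
\end{lemma}
\begin{proof}
On a bounded interval, $\vec v$ has precompact range, so the local energy is small for one fixed $\tau$. This proves the first claim. By Arzel\`a-Ascoli and the equation, a subsequence converges locally uniformly in $r>0$, and weakly at each time. The limit solves \eqref{ym} in distributions and inherits the energy and Strichartz bounds. It is therefore the solution given by the local theory.
\end{proof}

\subsection{Test waves}
Let $\mathcal S$ be the set of waves $\varphi=\operatorname{Re}\int e^{it\xi}J_2(r\xi)F(\xi)d\xi$ with $F\in C_c^\infty((0,\infty))$. It is dense in the space of free waves and invariant under $\partial_t$. By non-stationary phase,
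\begin{equation}\label{disp}
|\varphi|+|q_\varphi|\le C_\varphi\min(r,1)\,t^{-1/2}(1+|t-r|)^{-10},\qquad t\ge1.
\end{equation}
By density, every free wave satisfies
\begin{equation}\label{dec}
\lim_{t\to\infty}\big(\|v\|_\infty+\|v\|_2+\|\Pi_v\|\big)=0,\qquad\lim_{r_0\to\infty}\limsup_{t\to\infty}\int_{|r-t|>r_0}(v_t^2+q_v^2)\,rdr=0.
\end{equation}
Put $\Omega(f,\varphi)=\langle f_t,\varphi\rangle-\langle f,\varphi_t\rangle$. Since $\varphi=O(r^2)$ at the origin, integration by parts gives
\begin{equation}\label{pair}
\frac d{dt}\Omega(U,\varphi)=\int(6U^2-2U^3)\varphi\,dx,\qquad\langle p,\varphi_t\rangle+\langle q,q_\varphi\rangle=\Omega(U,\varphi_t)-\int U^2q_\varphi\,dr.
\end{equation}
By \eqref{disp}, the two integrals are $O(t^{-3/2})$ and $O(t^{-1/2})$, respectively.

For a fixed free wave $v$, let $d(u,t)=\inf_{\mu>0}\|\vec u(t)-\vec Q_\mu-\vec v(t)\|_\E$.

\begin{lemma}\label{close}
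For every $\varepsilon>0$ there is $\nu>0$ with the following property. If $u$ is a solution on $[t,T]$, with $t\ge1/\nu$ and $d(u,T)\le\nu$, then $d(u,t)\le\varepsilon$.
\end{lemma}
\begin{proof}
Consider a sequence of solutions of bounded energy, at times tending to infinity. We first claim that $d\to0$ if and only if $\|p-v_t\|+\|q-q_v\|\to0$. For $\tilde u=u-v$ we have
\[
\tilde q:=\tilde u_r+(1-\tilde u^2)/r=q-q_v+(2Uv-v^2)/r,
\]
and the last term tends to zero in $L^2(rdr)$ by \eqref{dec}. With $f=\tilde u-Q_\mu$ and $x=\log(r/\mu)$, we have $r\tilde q=\A f-f^2$. So $\|\tilde q\|$ is small if $\|f\|_{H^1}$ is. Conversely, suppose that $\|\tilde q\|$ is small, and choose $\mu$ with $\tilde u(\mu)=0$. Then \eqref{inv} and a continuity argument on expanding intervals around $x=0$ give $\|f\|_{H^1}\lesssim\|\tilde q\|$. This proves the claim.

Now let $T_n\ge t_n\to\infty$ and $d(u_n,T_n)\to0$. By \eqref{pair}, for each $\varphi\in\mathcal S$ the quantity $\langle p_n,\varphi_t\rangle+\langle q_n,q_\varphi\rangle$ changes by $o(1)$ between $t_n$ and $T_n$. By density, the same is true for $\varphi=v$. Since $\|p_n\|^2+\|q_n\|^2$ and $\|\vec v\|_\E$ are conserved, $\|p_n-v_t\|^2+\|q_n-q_v\|^2$ also changes by $o(1)$. The claim gives $d(u_n,t_n)\to0$.
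\end{proof}

\subsection{Choosing $\lambda(t)$}
The derivative of $\int(u-Q_\lambda)\,dw$ with respect to $\log\lambda$ is $-\frac23+O(\|u-Q_\lambda\|_\infty)$. Thus, when $\|u-Q_\mu\|_\infty$ is small, there is a unique $\lambda$ with $\lambda/\mu$ near $1$ such that
\begin{equation}\label{orth}
u=Q_\lambda+\e,\qquad\int\e\,dw=0.
\end{equation}
Moreover, $|\log(\lambda/\mu)|\lesssim|\int(u-Q_\mu)\,dw|$, with $w$ taken at scale $\mu$. The scale depends continuously on $u$, and is $C^1$ in time. We set
\[
\omega=\lambda'/\lambda,\qquad\delta=\|\e\|_\infty+\|\e\|_2+\|\Pi\|.
\]
By \eqref{dec}, for large $t$ and small $d(u,t)$,
\begin{equation}\label{small}
\delta+\|\vec u-\vec Q_\lambda-\vec v\|_\E\lesssim d(u,t)+o(1),
\end{equation}
where $o(1)$ depends only on $v$ and $t$. We have $Q_t=\omega\phi$, $w_t=-\omega w_x$, and
\begin{equation}\label{eps}
\e_t=p-\omega\phi,\qquad r^2p_t=\phi^{-1}(\phi\A\e)_x-6Q\e^2-2\e^3=\e_{xx}+(6\phi-4)\e-6Q\e^2-2\e^3.
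\end{equation}
Differentiating \eqref{orth}, we obtain
\begin{equation}\label{om}
\int\e_t\,dw=\omega\int\e w_{xx}dx,\qquad\big(\tfrac23+O(\delta)\big)\omega=\int p\,dw=\int\Pi w_{xx}dx.
\end{equation}

\section{The modulation inequality}
In this section $u$ is any solution with $\delta\le\delta_0$ on a time interval, where $\delta_0$ is a small absolute constant. Define
\[
K=\|\Pi\|_w^2,\qquad D=\lambda^{-2}\int\phi\e^2dx,\qquad B=\int_0^\infty\Big(\frac{\e^2}{r^2}+\Pi^2\Big)dr,\qquad M_0=\int pw\,dx=\int\Pi\,dw.
\]
Let $\gamma$ be a primitive of
\[
\gamma'=\int\e_tw\,dx=M_0-\tfrac23\omega.
\]
By \eqref{om} and the bounds on $w_x$,
\begin{equation}\label{basic}
M_0^2+\omega^2+\gamma'^2\lesssim K,\qquad K+D\lesssim\delta^2/\lambda^2,\qquad\lambda K+\lambda^{-1}\|\e\|_w^2\lesssim B.
\end{equation}
In particular $|\lambda'|\lesssim\delta$.

We compute with solutions whose data differ from $\vec Q_1$ by elements of $C_c^\infty((0,\infty))$. For these, all boundary terms vanish. The estimates \eqref{Dest} and \eqref{mor} below extend to all solutions, in time-integrated form, by continuous dependence and Fatou's lemma. We use \eqref{Nder} only for smooth solutions.

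\subsection{A monotone functional}
For a function $f(x)$, define $\tilde f=f-c_f\phi$ by requiring $\int\chi\phi\tilde f\,dx=0$, and put
\[
\K f=c_fQ\phi+\phi^{-2}\int_x^\infty\chi\phi\tilde f\,dx'.
\]
The second term is supported in $[-2,2]$. Integrating by parts in the case of $\K(f_x)$, we see that
\begin{equation}\label{Kb}
\|\phi^{-1}\K f\|_\infty+\|\phi^{-1}(\K f)_x\|_w+\|\phi^{-1}\K(f_x)\|_w\lesssim\|f\|_w.
\end{equation}
For a small absolute constant $\eta>0$, define $\sigma$, $M$ and $N$ by
\[
\sigma_x=2\e+\eta(\K\e-Q\e),\qquad\int\sigma\,dw=0,\qquad M=\int pw(1+\sigma)\,dx,\qquad N=M-M_0.
\]
For $\eta=0$, the function $\phi(1+\sigma)$ is the first order approximation to a zero mode of $\partial_x-2u$. The term containing $\eta$ is added to gain control of $D$.

\begin{proposition}\label{key}
If $\eta$, and then $\delta_0$, are small enough, then $M$ is locally Lipschitz, and $\D:=2\gamma'M-M'$ satisfies
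\begin{equation}\label{Dest}
\D\approx K+D,\qquad M^2\lesssim K+D.
\end{equation}
In addition, $|N|\lesssim B$, and
\begin{equation}\label{Nder}
|M_0'|\lesssim\omega^2+D,\qquad N'\ge\tfrac19\omega^2-2M_0^2-C(D+\|\e_t\|_w^2).
\end{equation}
All constants are absolute.
\end{proposition}
\begin{proof}
Until $\eta$ is fixed in Step 4, constants do not depend on it.

\textbf{Step 1}: We estimate $\sigma$ and $N$. By \eqref{Kb} and the Poincar\'e and Cauchy-Schwarz inequalities,
\[
|\sigma_x|\lesssim|\e|+\phi\|\e\|_w,\qquad\|\sigma\|_w+\|\sigma_x\|_w\lesssim\|\e\|_w\le\delta,\qquad|\sigma|\lesssim\lambda D^{1/2}\phi^{-1/2}.
\]
Since $p=-\Pi_x$, we have $N=\int\Pi(w\sigma)_xdx$, and so
\[
|N|\lesssim K^{1/2}\|\e\|_w+\int w|\Pi\e|\,dx.
\]
By \eqref{basic}, this gives $|N|\lesssim B$. The last integral is also at most $\|\Pi\|\,\|w\e/r\|_2\lesssim\delta D^{1/2}$. Thus
\begin{equation}\label{Nsmall}
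|N|\lesssim\delta(K+D)^{1/2},\qquad M^2\lesssim K+D.
\end{equation}

\textbf{Step 2}: We compute the contribution of $p_t$ to $M'$. By \eqref{eps},
\[
4\lambda^2\int p_tw(1+\sigma)dx=-\int\phi\,\sigma_x\A\e\,dx-\int\phi(6Q\e^2+2\e^3)(1+\sigma)dx.
\]
Since $-2\int\phi\e\A\e\,dx=6\int Q\phi\e^2dx$, the quadratic terms without $\eta$ cancel. The terms of higher order are $O(\delta\lambda^2D)$, because
\[
\int\phi\e^2|\sigma|dx\lesssim\lambda D^{1/2}\int\phi^{1/2}\e^2dx\le\lambda^2D\|\e\|_2.
\]
Next, $\A\e=\A\tilde\e=\phi(\tilde\e/\phi)_x$ and $\K\e-Q\e=-Q\tilde\e+\phi^{-2}\int_x^\infty\chi\phi\tilde\e\,dx'$. Hence
\[
\int\phi(\K\e-Q\e)\A\e\,dx=\int\big(3Q^2\phi-\tfrac12\phi^2+\chi\big)\tilde\e^2dx\approx\int\phi\tilde\e^2dx\approx\lambda^2D.
\]
For the last comparison we used $\frac23c_\e=-\int\tilde\e\,dw$, which follows from \eqref{orth}. Therefore
\begin{equation}\label{pot}
\int p_tw(1+\sigma)dx=-\eta D_1+O(\delta D),\qquad D_1\approx D.
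\end{equation}

\textbf{Step 3}: We compute the rest of $M'$. Let $\Gamma=\Pi-\omega(1+Q)$. Then $\Gamma_x=-\e_t$, $\int\Gamma\,dw=\gamma'$ and $\|\Gamma\|_w\lesssim K^{1/2}$. Differentiating the definition of $\sigma_x$ gives
\[
\sigma_t=-2\Gamma+\eta(Q\Gamma+Z)+c(t),\qquad Z_x=\phi\Gamma-\omega\phi\e+\K\big((\omega\e-\Gamma)_x\big)-\omega(\K\e)_x,\qquad\int Z\,dw=0.
\]
By \eqref{Kb}, $\|Z\|_w+\|Z_x/\phi\|_w\lesssim K^{1/2}$. Since $\int\sigma_t\,dw=\omega\int\sigma w_{xx}dx$, we have $c(t)=2\gamma'+O((\eta+\delta)K^{1/2})$. Using $\omega w_x+2w\Gamma=2w\Pi$, we find
\[
\int p\,(w(1+\sigma))_t\,dx=-2\int pw\Pi\,dx+c(t)M_0+\eta\int pw(Q\Gamma+Z)dx-\omega\int pw_x\sigma\,dx.
\]
The first term equals $-K$. The last equals $-\omega\int\Pi(w_x\sigma)_xdx=O(\delta K)$. The integral multiplying $\eta$ is
\[
\tfrac12\int\Pi^2(wQ)_xdx-\tfrac\omega2\int\Pi(Qw_x)_xdx+\int\Pi(w_xZ+wZ_x)dx=O(K),
\]
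since $w\phi\le w_x$. Together with \eqref{pot}, this yields
\begin{equation}\label{Mder}
M'=2\gamma'M_0-K-\eta D_1+O\big((\eta+\delta)K+\delta D\big).
\end{equation}

\textbf{Step 4}: We fix $\eta$ small, and then $\delta_0\ll\eta$. Then \eqref{Dest} follows from \eqref{Mder} and \eqref{Nsmall}. By \eqref{eps} and \eqref{om},
\[
M_0'=-\big(\tfrac23+O(\delta)\big)\omega^2+O(D).
\]
Let $K_0=\|\omega(1+Q)+\gamma'\|_w^2$. The Poincar\'e inequality for $\Gamma$ gives $K^{1/2}=K_0^{1/2}+O(\|\e_t\|_w)$. By \eqref{mom},
\[
2\gamma'M_0+\tfrac23\omega^2=K_0+\gamma'^2,\qquad K_0=M_0^2+\tfrac29\omega^2\le2M_0^2+\gamma'^2.
\]
Subtracting $M_0'$ from \eqref{Mder}, we get $N'\ge\gamma'^2-\frac12K_0-C(D+\|\e_t\|_w^2)$. Since $\gamma'^2-\frac12K_0\ge\frac12K_0-2M_0^2$, this proves \eqref{Nder}.
\end{proof}

\subsection{A Morawetz estimate}
\begin{lemma}
With $C$ absolute and $C_E$ depending only on the energy,
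\begin{equation}\label{mor}
\int_{t_1}^{t_2}B\,dt\le C_E+C\int_{t_1}^{t_2}\lambda M^2dt.
\end{equation}
\end{lemma}
\begin{proof}
Write $B_1=\int\e^2r^{-2}dr$ and $B_2=\int\Pi^2dr$. The functionals
\[
I_1=\int p\big(\e_x+\tfrac12\e\big)dr,\qquad I_2=\int\Pi\e\,dr
\]
are bounded in terms of the energy. By \eqref{eps} and integration by parts,
\[
I_1'=\int\big(-\tfrac{15}4+O(\phi+\delta)\big)\frac{\e^2}{r^2}dr-\omega\int\Pi\,\partial_r\big(r\phi_x+\tfrac r2\phi\big)dr\le-3B_1+C\lambda D+C|\omega|(\lambda B_2)^{1/2}.
\]
Here we used $\int\phi\e^2r^{-2}dr\lesssim(\lambda DB_1)^{1/2}$. Next, \eqref{eps} gives
\[
\Pi_t=-r^{-2}(\e_x+2\e)+O\Big(\int_r^\infty|\e|\,r'^{-3}dr'\Big),
\]
so $\int\Pi_t\e\,dr=O(B_1)$, by integration by parts and Hardy's inequality. As $\int\Pi p\,dr=\frac12B_2$,
\[
I_2'\ge\tfrac12B_2-CB_1-C|\omega|(\lambda B_2)^{1/2}.
\]
Thus $cB\le(\theta I_2-I_1)'+C\lambda\D$ for small absolute $\theta,c>0$. Finally, $\lambda|M|\lesssim\delta$, and
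\[
(\lambda M)'=\lambda(\omega+2\gamma')M-\lambda\D\le-\tfrac12\lambda\D+C\lambda M^2.
\]
Integrating the last two differential inequalities proves the lemma.
\end{proof}

\subsection{Estimates on $\gamma$ and $\lambda$}
For $R>0$, let $\chi_R=\chi(r/R)$ and $\gamma_R=\gamma-\int\e w\chi_R\,dx$. By \eqref{orth},
\[
\gamma_R'=\int\Pi\,\big(w(1-\chi_R)\big)_xdx-\omega\int(\phi w+\e w_x)(1-\chi_R)dx.
\]
The two terms are bounded by multiples of $(\int_{r>R}\Pi^2dx)^{1/2}$ and $|\omega|\min(1,\lambda/R)$. Using \eqref{basic} and the Cauchy-Schwarz inequality, we get
\begin{equation}\label{gam}
|\gamma_R'|\lesssim\min\Big(\frac\delta R,\sqrt{\frac BR}\Big),\qquad|\gamma-\gamma_R|\lesssim\min\Big(\delta\sqrt{1+\log_+(R/\lambda)},\sqrt{RB}\Big).
\end{equation}

\begin{lemma}\label{scale}
Let $t,t'$ be two times, $R\ge|t-t'|$, and $\ell=1+\log_+(R/\lambda(t))$. Let $A$ be the integral of $|M|$ over the interval between $t$ and $t'$. Then
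\begin{equation}\label{two}
\Big|\log\frac{\lambda(t')}{\lambda(t)}\Big|\lesssim A+\sqrt\ell,\qquad|\gamma(t')-\gamma(t)|\lesssim\sqrt{A+\ell}.
\end{equation}
If $t<t'$ and $M\ge0$ on $[t,t']$, then
\begin{equation}\label{low}
\log\frac{\lambda(t')}{\lambda(t)}\ge-C-C\big(\delta(t)+\delta(t')\big)\sqrt\ell.
\end{equation}
\end{lemma}
\begin{proof}
Let $L=\log(\lambda(t')/\lambda(t))$ and $G=\gamma(t')-\gamma(t)$. We have $\frac23\omega+\gamma'=M-N$, $|N|\lesssim B$ and $\lambda M^2\lesssim\delta_0|M|$. So, for small $\delta_0$, \eqref{mor} and \eqref{gam} give
\[
\Big|\tfrac23L+G-\int_t^{t'}M\Big|\le C+\tfrac12A,\qquad|G|\lesssim1+\big(\delta(t)+\delta(t')\big)\sqrt{\ell+|L|}.
\]
Absorbing $\sqrt{|L|}$ by Young's inequality gives \eqref{two}. If $t<t'$ and $M\ge0$, then $-\frac23L\le C+|G|$, and \eqref{low} follows in the same way.
\end{proof}

\section{Construction of the solutions of Theorem \ref{thmA}}
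For large $T$ and any $\mu>0$, consider the data
\[
u(T)=Q_\mu+v(T),\qquad u_t(T)=v_t(T)+\alpha\phi.
\]
Here $\lambda(T)=(1+o(1))\mu$, $\phi$ and $\sigma$ are determined by $u(T)$, and $o(1)$ is uniform in $\mu$ as $T\to\infty$. The quantity $M(T)$ is affine in $\alpha$, with slope $\frac23+o(1)$. At $\alpha=0$ it is $o(1)/\mu$, by \eqref{small}, \eqref{basic} and \eqref{Nsmall}. We choose $\alpha$ so that $M(T)=0$. Then $\|\alpha\phi\|=o(1)$, and the data depend continuously on $\mu$.

By Lemma \ref{close} and \eqref{small}, there is $T_0$ with the following property. For all large $T$ and all $\mu$, the smallness hypotheses of Lemma \ref{cauchy} and Section 5 hold, and $|\lambda'|\le1$, on the part of $[T_0,T]$ where the solution exists. Since
\begin{equation}\label{mono}
(e^{-2\gamma}M)'=-e^{-2\gamma}\D\le0,
\end{equation}
we have $M\ge0$ there.

Fix $\lambda_*$ and $T$. Let $S$ be the set of $\mu$ for which the solution exists on $[T_0,T]$ and $\lambda(T_0)>\lambda_*$. This set is open. It contains all large $\mu$, by Lemma \ref{cauchy} and $|\lambda'|\le1$. For $\mu\in S$, \eqref{low} gives
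\begin{equation}\label{apriori}
\lambda(t)\ge\lambda_*\exp\Big(-C\sqrt{1+\log_+(t/\lambda_*)}\Big),\qquad T_0\le t\le T,
\end{equation}
with $C$ independent of $T$ and $\mu$. In particular, $\mu_T:=\inf S>0$. By continuous dependence, the solution $u^T$ with $\mu=\mu_T$ satisfies \eqref{apriori} as long as it exists. By Lemma \ref{cauchy}, it exists on all of $[T_0,T]$. Since $\mu_T\in\overline S\setminus S$, its length scale at $T_0$ equals $\lambda_*$.

The length scales of the $u^T$ are $1$-Lipschitz and satisfy \eqref{apriori}. Along a sequence $T\to\infty$ they converge locally uniformly to a positive function $\lambda$, and, by Lemma \ref{cauchy}, the $u^T$ converge weakly at each time to a solution $u$ on $[T_0,\infty)$. Condition \eqref{orth} passes to the limit, and $\lambda(T_0)=\lambda_*$. By Lemma \ref{close}, \eqref{small} and weak lower semicontinuity, $\|\vec u(t)-\vec Q_{\lambda(t)}-\vec v(t)\|_\E\to0$. \qed

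\section{Construction of the solutions of Theorem \ref{thmB}}
Definition \ref{adm} implies, for $t\geq1$,
\[
t^{-1/5}\lesssim h^2\lesssim\Theta\to0,\qquad\int_t^\infty h^js^{-2}ds\lesssim\frac{h(t)^j}t\quad(j=1,2),\qquad\mu(t)=t^{o(1)}.
\]

\subsection{Estimates on $v$}
\begin{lemma}\label{vlem}
Both $v$ and $v_t$ are free waves, $\Pi_v(t,0)=-\frac23a'(t)$, and, for $t\ge1$,
\begin{align*}
|\partial_{t,r}^\alpha v|\lesssim h(t)t^{-2}r^{2-|\alpha|}\quad(|\alpha|\le2),\qquad|\Pi_v|&\lesssim h(t)/t,&&r\le t/2,\\
|v|+r|\Pi_v|+r|v_t+v_r|&\lesssim h(r),&&r\ge t/2.
\end{align*}
\end{lemma}
\begin{proof}
The function $v/r^2$ is a spherical average of plane waves on $\mathbb R^{1+6}$, so $\Box v=0$. Formula \eqref{va} sends $e^{i\xi t}$ to $-\frac43J_2(\xi r)e^{i\xi t}$. Hence $\|\vec v\|_\E^2$ is a constant multiple of $\|a\|^2_{\dot H^{1/2}}\approx\iint|a(s)-a(r)|^2(s-r)^{-2}dsdr$. For $r\ge\frac12$ and $|s|\le3r$, admissibility gives
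\begin{equation}\label{osc}
|a(s)-a(r)|\lesssim h(r)\,(r/|s|)^{1/10}\,|s-r|/r,
\end{equation}
and likewise for $a(-\cdot)$. So $a\in\dot H^{1/2}$. Since $a',a''\in L^2$, also $a'\in\dot H^{1/2}$.

Next, $v=-r\Psi_r$ and $\Pi_v=\Psi_t$, where $\Psi=-\frac4{3\pi}\int_{-1}^1a(t+rs)\sqrt{1-s^2}\,ds$. This and \eqref{va} give the statements for $r\le t/2$. Integrating by parts, we can write each of $v$ and $r\Pi_v$ as $\int(a(t+rs)-a(r))n(s)ds$, with $|n^{(j)}|\lesssim(1-s^2)^{-1/2-j}$ for $j=0,1$. For $r\ge t/2$, these integrals are $O(h(r))$ by \eqref{osc}. Finally,
\[
r(v_t+v_r)=\int(1+s)n(s)\,\partial_s\big(a(t+rs)-a(r)\big)ds.
\]
For $s\ge\frac12$ the derivative is $O(h(r))$. For $s\le\frac12$ we integrate by parts and use \eqref{osc}.
\end{proof}

Consequently, if $\lambda=t^{o(1)}$, then
\begin{equation}\label{tiny}
\Big|\int v\,dw\Big|+\Big|\int v_tw\,dx+\tfrac23a'\Big|+\big\|(1+Q)(|v|+|v_t|+|q_v|)\big\|_2\le t^{-2+o(1)}.
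\end{equation}

\subsection{Uniform estimates on backward solutions}
Let $u$ be the solution having the same Cauchy data at $t=T$ as the function $Q_{\mu(t)}+v$. It is smooth, and has one more derivative in the energy space. By Lemma \ref{close} and \eqref{small}, $\delta(t)\to0$ as $t\to\infty$, uniformly in $T\ge t$. Put
\[
V=(1-\chi(4r/t))v,\qquad g=\e-V,\qquad z=q-q_V,
\]
\[
Y^2=\int_0^\infty\Big(z_t^2+z_r^2+\frac{1+2U^2}{r^2}z^2\Big)rdr,\qquad W=\int_0^\infty\Big(z^2+\frac{g^2}{r^2}+(p-V_t)^2\Big)dr,\qquad y=Y+\frac ht.
\]
At $t=T$, $z$ has the Cauchy data of $q_{v-V}-(2(1+Q_{\mu(t)})v+v^2)/r$. Lemma \ref{vlem} and \eqref{tiny} therefore give
\begin{equation}\label{final}
|\log(\lambda/\mu)|+|M_0|\le T^{-2+o(1)},\qquad Y\lesssim h/T,\qquad W\lesssim h^2/T,\qquad\text{at }t=T.
\end{equation}
Assume that, on an interval $[t_1,T]$ with $t_1\ge T_0$,
\begin{equation}\label{boot}
|\log(\lambda/\mu)|\le1,\qquad|M_0|\le h/t,\qquad Y\le C_*h/t.
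\end{equation}
We will improve all three bounds by choosing $C_*$, and then $T_0$, large. Implicit constants are independent of $C_*$ and $T$. By $o(1)$ we mean a quantity which tends to zero as $t\to\infty$, uniformly in $T$, for fixed $C_*$.

\textbf{Step 1}: We prove fixed time estimates. From $rq=\A\e-\e^2$ we get
\begin{equation}\label{gz}
\A g=rz+2(1+Q)V+\e^2,\qquad\A g_t=rz_t+2\e g_t+2UV_t+2\omega\phi\e.
\end{equation}
Since $\|V/r\|_2+\|V/r\|_\infty\lesssim h/t$ and $\int g\,dw=-\int V\,dw$, \eqref{coer} gives $\|g/r\|_{H^1}\lesssim y+\delta\|g/r\|_2$. The last term can be absorbed. In particular, $|U|/r\lesssim y$ on the support of $V$, so $\|UV_t\|_2+\|Uq_V\|_2\lesssim y$. By \eqref{om} and $|\lambda\omega|\lesssim1$, we also have $\|\omega\phi\e\|_2+|\int g_t\,dw|\lesssim y$. Applying \eqref{coer} to $g_t$, we conclude that
\begin{equation}\label{ell}
\|\e/r\|_2+\|\e/r\|_\infty+\|g_t\|_{H^1}+D^{1/2}+\|\e_t\|_w\lesssim y.
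\end{equation}

\textbf{Step 2}: We estimate $\omega$ and $M_0$. By \eqref{sys}, $r(p-V_t)_t=z_x-z+2Uq-r\Box V$, which is $O(y)$ in $L^2(dx)$. Since $p-V_t=g_t+\omega\phi$, it follows that $|W'|\lesssim y(y+|\omega|)$. Hardy's inequality and Lemma \ref{vlem} give $B\lesssim W+h^2/t$. Also, $\sup_rg^2/r\lesssim\int(g_r^2+g^2/r^2)dr\lesssim W+h^2/t$, by \eqref{gz}. Hence
\[
B+\sup_r\frac{\e^2}r\lesssim\frac{h^2}t+\int_t^Ty(y+|\omega|)ds.
\]
On the other hand, integrating \eqref{Nder} and using $|N|\lesssim B$, we have
\[
\int_t^T\omega^2ds\lesssim B(t)+B(T)+\int_t^T(M_0^2+y^2)ds.
\]
We absorb the term $y|\omega|$ by Young's inequality, and then integrate $|M_0'|\lesssim\omega^2+y^2$. The result is
\begin{equation}\label{quad}
|M_0|+B+\sup_r\frac{\e^2}r+\int_t^T\omega^2ds\lesssim\frac{C_*^2h^2}t.
\end{equation}
This improves the second bound of \eqref{boot}.

\textbf{Step 3}: We estimate $Y$. By \eqref{sys},
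\[
z_{tt}-z_{rr}-\frac{z_r}r+\frac{1+2U^2}{r^2}z=\frac Fr,\qquad F=2(q^2-p^2)-\frac{2U^2}rq_V-(\partial_x+2)\Box V.
\]
Using \eqref{dec}, choose $r_0$ so that $(q_V,V_t)$ has norm at most $1/C_*$ in $L^2(\{|r-t|>r_0\},rdr)$ for large $t$. Define $X$ like $Y$, but with the integral restricted to $r<t-r_0$. The flux through $r=t-r_0$ contributes a nonnegative term to $(X^2)'$. So, with $\tilde F=|F|+|Upz|$, the energy identity gives
\[
Y(t)\lesssim\frac ht+\int_t^T\|\tilde F\|_2\,ds,\qquad X(t)\lesssim\frac ht+\int_t^T\|\mathbf 1_{r<s-r_0}\tilde F\|_2\,ds.
\]
Insert $q=q_V+z$ and $p=V_t+g_t+\omega\phi$. Lemma \ref{vlem} gives $|q_V+V_t|\lesssim h/t$, and $\|q_V\|_2+\|V_t\|_2\lesssim1/t$. Thus $\|q_V^2-V_t^2\|_2\lesssim h/t^2$. The same bound holds for $(\partial_x+2)\Box V$ and $\omega\phi V_t$. Also $\|U^2q_V/r\|_2\le o(1)y/t$. Therefore
\[
\tilde F\lesssim(|q_V|+|V_t|)(|z|+|g_t|)+F_1,\qquad\|F_1\|_2\lesssim\frac h{t^2}+y^2+\omega^2+o(1)\frac yt.
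\]
By \eqref{quad}, $\int_t^T\|F_1\|_2\lesssim h/t$ when $T_0$ is large. In the region $|r-t|>r_0$, the product has norm $O(y/(C_*t))=O(h/t^2)$. Hence $X\lesssim h/t$.

It remains to treat the strip $|r-t|\le r_0$. At $r=t-r_0$ we have $|z|\lesssim X$. At the same point, \eqref{gz} gives
\[
|g_t(x)|=\Big|\int_{-\infty}^xe^{-2(x-x')}\big(rz_t+2Ug_t+2UV_t+2\omega\phi\e\big)(x')\,dx'\Big|\lesssim X+\big(C_*^{-1}+o(1)\big)y\lesssim\frac ht.
\]
The strip has length $O(r_0/t)$ in $x$, so $z$ and $g_t$ vary by $o(1)y$ across it. Thus the product has norm $O(h/t^2)$ on the strip as well. We obtain $Y\lesssim h/t$, which improves the third bound of \eqref{boot} for large $C_*$. We now fix $C_*$.

\textbf{Step 4}: We identify $\lambda$. Let $\mathcal G=\int(\e-v)w\,dx$. The integral converges absolutely, because $(U-v)(T)=1+Q_{\mu(T)}$ and $(U-v)_t$ is bounded in $L^2(rdr)$. By \eqref{orth} and \eqref{tiny},
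\[
\big(\tfrac23\log(\lambda/\mu)+\mathcal G\big)'=M_0-\tfrac23a'-\int v_tw\,dx+\omega\int v\,dw=M_0+O(t^{-2+o(1)}).
\]
In view of \eqref{final} and \eqref{quad}, the estimate
\begin{equation}\label{law}
|\log(\lambda/\mu)|\lesssim\Theta(t),
\end{equation}
which closes the bootstrap, will follow once we show that $|\mathcal G(t)|\lesssim\Theta(t)$.

Fix $t$. For $s\ge t$, let $\zeta=\sqrt t-i(s-t)$, $\rho=\sqrt{\zeta^2+r^2}$, and (see \cite[6.611]{GR})
\[
\kappa=\int_0^\infty e^{-\zeta\xi}J_2(r\xi)d\xi=\frac{r^2}{\rho(\rho+\zeta)^2},\qquad\varphi(s,r)=\tfrac12\operatorname{Im}\kappa.
\]
Then $\Box\varphi=0$ in the variables $(s,r)$. We have $|\rho+\zeta|\approx|\zeta|+r$, $|\rho|^2\approx(|\zeta|+r)|\zeta+ir|$ and $\kappa_\zeta=-\kappa(\zeta\rho^{-2}+2\rho^{-1})$. Hence
\[
|\varphi|+\sqrt t\,|\varphi_s|\lesssim r^2(|\zeta|+r)^{-5/2}|\zeta+ir|^{-1/2}.
\]
For $r\ge2|\zeta|$, $r\kappa=1-2\zeta/r+\dots$ is a convergent power series in $\zeta/r$, so $|\varphi|\lesssim|\zeta|r^{-2}$ and $|\varphi_s|\lesssim r^{-2}$. At $s=t$ we have $\varphi=0$ and $\varphi_s=m/r^2$, with $|m|\lesssim r^4/t^2$ and $|1-m|\lesssim\sqrt t/r$.

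These bounds justify the first identity of \eqref{pair}, with $\Omega(U-v,\varphi)$ on the left-hand side. They also give $|\Omega(U-v,\varphi)(T)|\lesssim\mu(T)^2/T$, since $\sqrt t\,|\zeta|\gtrsim T$ at $s=T$, and
\[
\int U^2|\varphi|dx\lesssim\frac{\lambda^2}{|\zeta|^3}+\|\e/r\|_\infty^2\int_0^{2|\zeta|}|\varphi|\,rdr+|\zeta|\,\|\e/r\|_2^2\lesssim\frac{\lambda(s)^2}{|\zeta|^3}+\frac{h(s)^2}s.
\]
Integrating over $t\le s\le T$, we get $|\int(U-v)(t)\,m\,dx|\lesssim\Theta(t)$. Finally, $|\e-v|\lesssim\min(1,r/t)$ and $|w-m|\lesssim\min(1,\sqrt t/r)$, so
\[
\Big|\mathcal G-\int(U-v)m\,dx\Big|\le\int(1+Q)|m|\,dx+\int|\e-v||w-m|\,dx\lesssim t^{-1/2}\log t\lesssim\Theta(t).
\]
This proves \eqref{law}. By Lemma \ref{cauchy}, $u$ exists and satisfies all of the above estimates on $[T_0,T]$.

\textbf{Step 5}: We estimate the remainder. The functions $p_1=p-v_t$ and $q_1=r^{-1}\A\e-q_v$ satisfy
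\begin{align*}
\partial_tp_1-\Big(\partial_r+\frac{1+2Q}r\Big)q_1&=\frac{2(1+Q)q_v}r-\frac{6Q\e^2+2\e^3}{r^2},\\
\partial_tq_1-\Big(\partial_r-\frac{2Q}r\Big)p_1&=-\frac{2(1+Q)v_t+2\omega\phi\e}r.
\end{align*}
The homogeneous system conserves $\|p_1\|^2+\|q_1\|^2$, and the data at $T$ have norm at most $T^{-1+o(1)}$. By \eqref{tiny}, \eqref{ell} and \eqref{quad}, the right-hand sides have norm $O(h^2/t+\lambda|\omega|y)$, whose integral over $[t,T]$ is $O(\Theta(t))$. Since $\A(\e-v)=rq_1+2(1+Q)v$, \eqref{coer}, \eqref{tiny} and \eqref{law} give
\[
\|\vec u-\vec Q_{\mu(t)}-\vec v\|_\E\lesssim\Theta(t),\qquad T_0\le t\le T.
\]
Letting $T\to\infty$ with Lemma \ref{cauchy} proves Theorem \ref{thmB}. \qed

\subsection{Proof of Corollary \ref{cor}}
Let $a(t)=-t\int_{|t|}^\infty\psi(s)f(s)s^{-2}ds$. This function is smooth and odd, and $a''=(\psi f)'/t$ for $t>0$. It is admissible with $h=C(10b+\log(1+t))^{-b}$, for which $\Theta\approx\log^{1-2b}t$. Sine inversion and the formula $J_2(z)=\frac{z^2}{3\pi}\int_{-1}^1e^{izs}(1-s^2)^{3/2}ds$ show that \eqref{va} and \eqref{v1} define the same wave. By \eqref{pil}, $\lambda_0'/\lambda_0-a'$ tends to zero and has derivative $-(\lambda_0'/\lambda_0)^2$. Integrating twice gives $\log\lambda_0=a+\log c_0+O(\log^{1-2b}t)$ for some $c_0>0$. Since $\|\partial_tQ_{\lambda_0(t)}\|\lesssim1/t$, the corollary follows from Theorem \ref{thmB}. \qed

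\section{Behavior of the length scale as in Theorem \ref{thmC}}
Let $u$ be a one-soliton solution. By \eqref{small}, $\delta\to0$, so Section 5 applies for large $t$. Constants may now depend on $u$.

\subsection{Proof of part (a)}
Since $|\lambda'|\lesssim\delta$, we have $\lambda=o(t)$. We claim that $M\ge0$. If $M(t_0)<0$, then $M<0$ on $[t_0,\infty)$ by \eqref{mono}, and \eqref{Dest} gives $(\log|M|)'\ge2\gamma'+c|M|$. Let $A(t)=\int_{t_0}^t|M|$. By \eqref{two},
\[
\log A'\ge cA-C\sqrt{A+\log t}-C\ge\tfrac c2A-\tfrac12\log t-C'.
\]
Thus $(e^{-cA/2})'\le-c't^{-1/2}$ for all large $t$, which is impossible. This proves the claim.

We may therefore apply \eqref{low} with $R=t'\to\infty$. It shows that $\liminf_{t'\to\infty}\log\lambda(t')/\sqrt{\log t'}\ge-C\delta(t)$ for every large $t$. Letting $t\to\infty$ finishes the proof. \qed

\subsection{An upper bound on $M$}
\begin{lemma}\label{harn}
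Let $T$ be large and $\ell=\log(T/\lambda(2T))$. Then, for $T\le t\le2T$,
\[
\lambda(t)\le e^{C\sqrt\ell}\lambda(2T),\qquad M(t)+\int_T^{2T}\D\le\frac{e^{C\sqrt\ell}}T.
\]
\end{lemma}
\begin{proof}
By (a), $\ell\to\infty$ as $T\to\infty$. Let $A(t)=\int_t^{2T}M$. We first show that $A(T/2)\lesssim\sqrt\ell$. If $A(T/2)>1$, there is $t'\in[T/2,2T]$ with $A(t')\le1$ and $M(t')\ge1/(2T)$. On $[T/4,t']$ we have $M>0$ and $(\log M)'\le2\gamma'-cM$. Applying \eqref{two} with base point $2T$, we get
\[
\log M(t)\ge-\log T+\tfrac c2A(t)-C\sqrt\ell,\qquad T/4\le t\le T/2.
\]
That is, $(e^{-cA/2})'\gtrsim T^{-1}e^{-C\sqrt\ell}$. Integration over $[T/4,T/2]$ gives the bound on $A(T/2)$.

By \eqref{two}, $\gamma$ and $\log\lambda$ now oscillate by $O(\sqrt\ell)$ on $[T/2,2T]$. There is a point of $[T/2,T]$ at which $M\lesssim\sqrt\ell/T$. Integrating \eqref{mono} from that point, and using $M\geq0$, proves the lemma.
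\end{proof}

\subsection{Proof of part (b)}
Suppose that \eqref{rate} holds. Let $L(s)=\log\lambda_0(e^s)$ for $s\ge0$, and $L(s)=L(0)$ for $s<0$. Then $L'\in L^2(\mathbb R)$. Let $\tilde L$ be the convolution of $L$ with a smooth compactly supported function of integral one, so that $\tilde L-L\to0$ at infinity. The even function $a(t)=\tilde L(\log|t|)$ is admissible with
\[
h(t)=(1+t)^{-1/10}+C\int|L'(s)|e^{-|s-\log(1+t)|/10}ds.
\]
Theorem \ref{thmB}, with $c_0=1$, gives the required solution.

Conversely, suppose that $\lambda=(1+o(1))\lambda_1$ with $\lambda_1$ nonincreasing. We may assume that $\lambda_1\to0$, since otherwise a constant $\lambda_0$ works. By (a) and Lemma \ref{harn}, $M\le t^{-1+o(1)}$. As $\lambda$ is bounded, \eqref{mor} shows that the numbers $b_j=\int_{2^j}^{2^{j+2}}B\,dt$, for large $j$, are summable. By \eqref{gam} with $R=2^j$, the averages of $\gamma$ over $[2^j,2^{j+1}]$ and $[2^{j+1},2^{j+2}]$ differ by $O(\sqrt{b_j})$.

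Let $L_j$ be the average of $\log\lambda$ over $[2^j,2^{j+1}]$. Since $\frac23\omega+\gamma'=M-N\ge-CB$,
\[
(L_j-L_{j+1})_+\lesssim\sqrt{b_j}.
\]
Hence $L_j^*=\min_{i\le j}L_i$ has square summable increments. Because $\lambda_1$ decreases to zero, $L_j^*-L_j\to0$. Using the monotonicity of $\lambda_1$ once more, $\log\lambda_1-L_j^*\to0$ uniformly on $[2^j,2^{j+1}]$. We define $\log\lambda_0$ by interpolating the values $L_j^*$ linearly in $\log t$. Then \eqref{rate} holds and $\lambda_1/\lambda_0\to1$. \qed

\subsection{Proof of part (c)}
Fix $\varphi\in\mathcal S$ of unit norm, with frequencies in $(1,2)$. Let $c_{T,R}(v)$ be the inner product in $\E$ of $v$ with the wave $\varphi((t-T)/R,r/R)$. For fixed $T$ and $R\in2^{\mathbb Z}$, these waves are orthonormal. Let $\mathcal U_T$ be the set of free waves such that
\[
|c_{T,R}(v)|>(R/T)^{1/20}\quad\text{for all }R\in2^{\mathbb Z}\text{ with }1\le R\le2\sqrt{T\beta(2T)}.
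\]
This set is open. By orthonormality, every free wave is within $O((\beta(2T)/T)^{1/40})$ of it. By Baire's theorem, $\bigcap_n\bigcup_{T>n}\mathcal U_T$ is a dense $G_\delta$. It thus suffices to show the following: if $u$ has radiation $v$, $T$ is large, and $\lambda(2T)\le\beta(2T)$, then $v\notin\mathcal U_T$.

Let $R$ be the least dyadic number with $R\ge\sqrt{T\lambda(2T)}$. By (a), it lies in the above range. Put $\theta=R/T\approx e^{-\ell/2}$ and $\Lambda=\theta^{-1/6}$. Then $2\Lambda R\le T$, and Lemma \ref{harn} gives
\begin{equation}\label{loc}
R\int_T^{2T}D\,dt+\sup_{[T,2T]}\frac\lambda R\le\theta^{1-o(1)}.
\end{equation}
We translate and rescale $u$ so that the time $T$ becomes $0$ and the length $R$ becomes $1$. By \eqref{pair} and the claim in the proof of Lemma \ref{close}, $\Omega(U,\varphi_t)\to c_{T,R}(v)$ as $t\to\infty$. By \eqref{pair} again,
\[
\Omega(U,\varphi_t)=c_{T,R}(v)+O(\Lambda^{-1/2}),\qquad\Lambda\le t\le2\Lambda.
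\]
Average this against a smooth bump function on $[\Lambda,2\Lambda]$, and integrate by parts in time to remove the derivative from $U$. By \eqref{disp} and the Cauchy-Schwarz inequality,
\[
|c_{T,R}(v)|\lesssim\Lambda^{-1/2}+\Lambda^2\Big(\frac1\Lambda\int_\Lambda^{2\Lambda}\int_0^\infty\frac{U^2\,rdr}{(1+r^2)^2}\,dt\Big)^{1/2}.
\]
Now $D=4\int\e^2(\lambda^2+r^2)^{-2}rdr$ and $\|1+Q\|^2=2\lambda^2$. So \eqref{loc} bounds the expression in parentheses by $\theta^{1-o(1)}$. Therefore $|c_{T,R}(v)|\lesssim\theta^{1/12}+\theta^{1/6-o(1)}$, which is less than $\theta^{1/20}$ for large $T$. Hence $v\notin\mathcal U_T$. \qed

\end{document}
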